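\documentclass[10pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\dd}{\mathfrak d}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

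\title[Uniform second order bounds]{Uniform second order bounds for strongly competing Schr\"odinger equations with nontrivial grouping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B45, 35B65, 35B25, 35B53, 35J47, 35R35}
\keywords{Strong competition, segregation between groups, uniform Hessian bounds, Hamiltonian, one-dimensional symmetry}

\begin{document}

\begin{abstract}
Soave, Tavares, Terracini and Zilio proved that bounded solutions of
\[
-\Delta u_i=f_{i,\beta}(x,u)-\beta\sum_{j\ne i}a_{ij}u_i|u_i|^{p-1}|u_j|^{p+1},
\]
where groups of possibly sign-changing components compete, are locally H\"older continuous uniformly in $\beta$. Under the same assumptions, for every $p>0$ and in every dimension, we prove uniform estimates of second order. The solutions are locally bounded in $W^{2,1}\cap W^{1,\infty}$. Their Hamiltonian, the difference between the Dirichlet and the interaction energy densities, is locally bounded in $W^{1,q}$ for every finite $q$. Both statements are optimal, and hold across the singular set of the emerging free boundary. The Hessian of each component exceeds its Laplacian by a function bounded in $L^q$, in the sharp range $q<4$ if $p\ge1$, and for $q<3$ if $p<1$. We also prove that entire solutions of the homogeneous system with growth exponent below $3/2$ are affine or one-dimensional.
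\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mixtures of Bose--Einstein condensates, and the approximation of optimal partition problems for higher eigenvalues, lead to the system
\begin{equation}\label{sys}
-\Delta u_i=f_{i,\beta}(x,u)-\beta\sum_{j\neq i}a_{ij}u_i|u_i|^{p-1}|u_j|^{p+1}\quad\text{in }\Omega\subset\R^N,\qquad i=1,\dots,d,
\end{equation}
with $p,\beta>0$. The indices are divided into groups $I_1,\dots,I_m$. The coefficient $a_{ij}=a_{ji}$ is zero if $i$ and $j$ lie in the same group, and positive otherwise. On the forcing terms we assume, with constants independent of $\beta$:
\begin{itemize}
\item[(H)] if $p\ge1$, the $f_{i,\beta}$ are bounded on compact subsets of $\Omega\times\R^d$; if $p<1$, then $|f_{i,\beta}(x,s)|\le C_K\sum_{j\in I_h}|s_j|^p$ for $i\in I_h$, $s\in\R^d$ and $x\in K\Subset\Omega$.
\end{itemize}
As $\beta\to\infty$ the groups segregate, and the gradients of the components develop jumps along a free boundary. No uniform $C^{1,\alpha}$ estimate can therefore hold. Two questions remain.
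\begin{itemize}
\item[($i$)] Do the second derivatives satisfy a bound independent of $\beta$?
\item[($ii$)] Is there a first order quantity for which the $C^{1,\alpha}$ theory survives?
\end{itemize}

\subsection{Earlier results}
Uniform H\"older bounds go back to Caffarelli and Lin \cite{CL} for minimizers, and to Noris, Tavares, Terracini and Verzini \cite{NTTV} for positive solutions of the cubic system. For \eqref{sys} they are the main result of Soave, Tavares, Terracini and Zilio \cite[Theorem 1.2]{STTZ}.

\begin{thmA}
Let $N\ge1$, $p>0$, and assume \textup{(H)}. A family $\{u_\beta\}$ of solutions of \eqref{sys} which is bounded in $L^\infty(\Omega)$ is bounded in $C^{0,\alpha}(\Omega')$, for all $\Omega'\Subset\Omega$ and $\alpha\in(0,1)$.
\end{thmA}

For positive solutions, with one component in each group, $p\ge1$ and $pN\le2(p+1)$, Soave and Zilio \cite{SZ} proved uniform Lipschitz bounds. Dias and Tavares \cite{DT} treated variable coefficients. These estimates are of first order. Finer information near flat parts of the interface, again for positive solutions without grouping, is in \cite{SZ2,W3}.

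At the scale of the interface one meets entire solutions. For $p=1$ and two positive components, K.~Wang \cite{W1,W2} showed that those of linear growth are one-dimensional. Soave and Terracini \cite{ST} extended this to many positive components in pairwise competition and to growth below $3/2$. We shall use their result on partitions of the sphere \cite[Theorem 1.12]{ST}, which is elementary for $N=2$ and is due to Helffer, Hoffmann-Ostenhof and Terracini \cite{HHT} for $N=3$.

\begin{thmB}
If $\omega_1,\omega_2,\omega_3$ are disjoint nonempty open subsets of $\mathbb S^{N-1}$, their first Dirichlet eigenvalues satisfy $\max_k\lambda_1(\omega_k)\ge\frac32\left(\frac32+N-2\right)$.
\end{thmB}

\subsection{The problem and the main results}
The interaction in \eqref{sys} is $\beta\nabla W(u)$, where
\[
W(s)=\frac1{p+1}\sum_{i<j}a_{ij}|s_i|^{p+1}|s_j|^{p+1}.
\]
Using the Hilbert--Schmidt norm for matrices, we associate with a solution the functions
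\[
P=|\nabla u|^2-2\beta W(u),\qquad G=\sum_iG_i,\quad G_i=\big|\,|D^2u_i|-|\Delta u_i|\,\big|.
\]
For a one-dimensional solution without forcing, the Hamiltonian $P$ is constant and $G$ vanishes. We set $q_*=4$ if $p\ge1$, and $q_*=3$ if $p<1$.

\begin{theorem}\label{main}
Under the assumptions of Theorem A, for every $\Omega'\Subset\Omega$ the following bounds hold with constants independent of $\beta$:
\begin{enumerate}
\item $\|u_\beta\|_{W^{2,1}(\Omega')}+\|\nabla u_\beta\|_{L^\infty(\Omega')}+\|\beta W(u_\beta)\|_{L^\infty(\Omega')}\le C$;
\item $\|P_\beta\|_{W^{1,q}(\Omega')}\le C_q$ for every $q<\infty$; in particular $\{P_\beta\}$ is bounded in $C^{0,\alpha}_{\loc}(\Omega)$ for every $\alpha<1$;
\item $\|G_\beta\|_{L^q(\Omega')}\le C_q$ for every $q<q_*$.
\end{enumerate}
\end{theorem}

The point of the theorem is the control of second derivatives. Kato's inequality bounds $\Delta u_\beta$ in $L^1_{\loc}$, but the linear theory then bounds $D^2u_\beta$ only in weak $L^1$. In (2), neither of the two terms of $P_\beta$ is equicontinuous in general. The Lipschitz bound, asked for in \cite{STTZ}, is a by-product of the proof.

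\begin{corollary}\label{cor}
Let $u$ be a limit of $\{u_\beta\}$ along a sequence $\beta\to\infty$. Then $\nabla u\in BV_{\loc}(\Omega)$, $|\nabla u|^2\in W^{1,q}_{\loc}(\Omega)$ for all $q<\infty$, and $P_\beta\to|\nabla u|^2$ in $C^{0,\alpha}_{\loc}(\Omega)$ for all $\alpha<1$.
\end{corollary}

This is a quantitative form of the reflection law of \cite{STTZ}, valid on the whole of $\Omega$.

\begin{remark}[Optimality]
Take $f=0$ and one component from each of two or three groups. Minimizers with the boundary values of $(x_1^+,x_1^-)$, or of the planar triple junction formed by the three arches of $r^{3/2}|\sin(3\theta/2)|$, converge to these configurations, which are the unique segregated minimizers \cite{CTV}. The first limit is not in $W^{2,q}$ for any $q>1$, so (1) is optimal. In the second $|D^2u|\simeq r^{-1/2}$ off the free boundary, so (3) fails for $q=4$ by Fatou's lemma. Statement (2) fails for $q=\infty$ already for the single component $2+x_1+x_1x_2\log|x|$ near $0\in\R^2$. The case $p<1$, $3\le q<4$ of (3) is left open here.
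\end{remark}

The proof requires a classification of entire solutions, which extends those of \cite{W2,ST} to groups, sign-changing components and all exponents.

\begin{theorem}\label{entire}
Let $p>0$ and let $U$ solve $\Delta U=\nabla W(U)$ in $\R^N$, with $|U|\le C(1+|x|)^\gamma$ for some $\gamma<3/2$. Then one of the following holds.
\begin{itemize}
\item[(a)] At most one group is nontrivial, and $U$ is affine.
\item[(b)] Exactly two groups are nontrivial and, after a rotation and changes of sign of the components, $U=U(x_N)$. The nontrivial components are nonnegative and convex. Those of one group tend to $0$ at $-\infty$ and have a finite positive slope at $+\infty$; for the other group the two ends are exchanged.
\end{itemize}
\end{theorem}

The exponent $3/2$ is sharp, by the three-component solutions constructed for $p=1$ in \cite{BTWW}.

\subsection{Plan of the paper}
Section \ref{s:pre} contains preliminaries, and Section \ref{s:lim} classifies the limit profiles of low frequency. Section \ref{s:flat} sets up the analysis of flat interfaces. In Section \ref{s:ent} we prove Theorem \ref{entire}. Its scheme is that of Wang \cite{W1,W2}: decay of an excess in the style of Allard, obtained from the stationarity identity, followed by sliding. That decay stops at the width of the transition layer. In Section \ref{s:tilt} we remove this limitation by a blow-up argument modelled on Simon's proof of the Schauder estimates \cite{Si2}. The main difficulty there comes from components much smaller than the others in their group. Section \ref{s:proof} completes the proof of Theorem \ref{main}. The linear Liouville theorems are in the appendix.

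\section{Preliminary estimates}\label{s:pre}

Adding a variable if necessary, we assume $N\ge2$. We pass to subsequences without relabelling.

\subsection{Scaling and decay}
Put $\phi(t)=|t|^{p-1}t$ and $V_i(s)=\sum_ja_{ij}|s_j|^{p+1}$, so that $W_i:=\pa W/\pa s_i=V_i\,\phi(s_i)$ and $s\cdot\nabla W=(2p+2)W$. Let $X_h\subset\R^d$ be the coordinate subspace of the group $I_h$, and $s^h$ the projection of $s$ on $X_h$. We denote by $\cS(\Omega;\beta,\lambda)$ the set of locally bounded solutions of
\[
\Delta u=\beta\nabla W(u)-f\ \text{ in }\Omega,\qquad |f|\le\lambda,
\]
where for $p<1$ we also require $|f_i|\le\lambda|u^h|^p$ for $i\in I_h$. This last condition serves only to apply Theorem A. Solutions lie in $W^{2,q}_{\loc}$ for all $q<\infty$. The function $u(x+r\,\cdot)/\mu$ belongs to the class with parameters
\begin{equation}\label{scal}
\beta r^2\mu^{2p}\quad\text{and}\quad\max\{1,\mu^p\}\,\lambda r^2/\mu .
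\end{equation}
We call the first parameter the \emph{coupling}, and write
\[
M(x,r)=\sup_{B_r(x)}|u|,\qquad M_i(x,r)=\sup_{B_r(x)}|u_i|,\qquad u_{x,r}=\frac{u(x+r\,\cdot)}{M(x,r)} .
\]
Kato's inequality gives $\Delta|u_i|\ge\beta|W_i(u)|-\lambda$ and $\Delta|u|\ge-\lambda$. Hence
\begin{equation}\label{L1}
\fint_{B_r(x)}\big(\beta|\nabla W(u)|+|\Delta u|\big)\le C\big(r^{-2}M(x,2r)+\lambda\big).
\end{equation}
For each $h$, the function $z=\sum_{j\notin I_h}|u_j|$ satisfies
\begin{equation}\label{z}
\Delta z\ge c\beta|u^h|^{p+1}z^p-d\lambda,\qquad |\nabla W(u)|\le C|u|^{p+1}z^p .
\end{equation}
For every smooth compactly supported vector field $Y$ we have the stationarity identity
\begin{equation}\label{stat}
\int\Big[\big(|\nabla u|^2+2\beta W(u)\big)\dv Y-2\sum_iDY\,\nabla u_i\cdot\nabla u_i\Big]=-2\sum_i\int f_i\,\nabla u_i\cdot Y .
\end{equation}
The next lemma is a version, for all $p>0$, of a standard decay estimate (compare \cite[Lemma 2.2]{SZ}).

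\begin{lemma}\label{decay}
If $z\ge0$ and $\Delta z\ge\Lambda z^p-\lambda$ in $B_{2r}$, with $\Lambda>0$, then
\[
\Lambda\sup_{B_r}z^p\le C\big(r^{-2}\sup_{B_{2r}}z+\lambda\big).
\]
If $p>1$, then also $\sup_{B_r}z\le C\big((\Lambda r^2)^{-1/(p-1)}+\lambda r^2\big)$.
\end{lemma}

\begin{proof}
Testing with a cut-off bounds $\Lambda\fint_{B_{3r/2}}z^p$ as required. If $\Lambda t^p=\lambda$, then $\zeta=(z-t)^+$ is subharmonic, so $\sup_{B_r}\zeta^p\le C\fint_{B_{3r/2}}\zeta^p$. This proves the first claim. If $p>1$, then $\Delta\zeta\ge\Lambda\zeta^p$, and the Keller--Osserman bound gives $\zeta\le C(\Lambda r^2)^{-1/(p-1)}$ in $B_r$. By Young's inequality, $t\le(\Lambda r^2)^{-1/(p-1)}+\lambda r^2$.
\end{proof}

\subsection{Compactness}
A sequence $u_n\in\cS(\Omega_n;\beta_n,\lambda_n)$ is \emph{admissible} in the domain $\Omega$ if the $\Omega_n$ exhaust $\Omega$, $\lambda_n\to0$, and $u_n$ is locally uniformly bounded. If $\beta_n$ is bounded, it converges in $C^1_{\loc}$ to a solution with $f=0$.

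\begin{lemma}\label{comp}
Let $u_n$ be admissible, with $\beta_n\to\infty$. Then $u_n\to u$ locally uniformly and in $H^1_{\loc}$, $u$ takes values in $\bigcup_hX_h$, and $\beta_n|u_n||\nabla W(u_n)|\to0$ in $L^1_{\loc}$. In $\{u^h\ne0\}$ we have $\beta_nz_n^p\to0$ locally uniformly, the convergence is in $C^1_{\loc}$, and $u$ is harmonic.
\end{lemma}

\begin{proof}
Theorem A gives uniform convergence. Then \eqref{L1} gives $\nabla W(u)=0$, and gives strong $H^1_{\loc}$ convergence on testing $\Delta(u_n-u_k)$ with a cut-off times $u_n-u_k$. The last assertion follows from \eqref{z} and Lemma \ref{decay}. It implies that $\beta_n|u_n||\nabla W(u_n)|\to0$ locally uniformly on $\{|u|\ge t\}$, while the set $\{|u|<t\}$ contributes $O(t)$ to its integral by \eqref{L1}.
\end{proof}

Let $\cL(\Omega)$ be the set of such limits with $u\not\equiv0$. By a diagonal argument, this class is closed under rescaling, and its locally bounded sequences subconverge in $C_{\loc}\cap H^1_{\loc}$ to elements of $\cL\cup\{0\}$.

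\subsection{Almgren monotonicity formula}
As in \cite{CL,NTTV,STTZ}, set
\[
H(x,r)=r^{1-N}\int_{\pa B_r(x)}|u|^2,\qquad D(x,r)=r^{2-N}\int_{B_r(x)}\big(|\nabla u|^2+2\beta W(u)\big),\qquad\cN=\frac DH,
\]
omitting $W$ if $u\in\cL(\Omega)$. Elements of $\cL(\Omega)$ satisfy $\Delta|u|^2=2|\nabla u|^2$, and \eqref{stat} without $W$ and $f$. The usual consequences follow. We have $H>0$ and $rH'=2\cN H$. The frequency $\cN(x,\cdot)$ is nondecreasing, and is constant only if $u$ is homogeneous about $x$. The blow-ups $u_{x,r}$, $r\to0$, subconverge to homogeneous elements of $\cL(\R^N)$ of degree $\cN(x,0^+)$, and this degree is positive if $u(x)=0$. If $\Omega=\R^N$, then $\cN(x,\infty)$ does not depend on $x$, and when it is finite the blow-downs are homogeneous of that degree. Since blow-ups are nontrivial, $\{u=0\}$ has no point of density one, and so has measure zero.

\begin{lemma}\label{doub}
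Let $u_n$ be admissible, with $\beta_n\to\infty$ and limit $u\in\cL(\Omega)$. Let $K\subset\Omega$ be compact, $r_0<\dist(K,\pa\Omega)$ and $\kappa\in[1,2)$, and suppose that $u$ satisfies $\cN(x,r_0)<\kappa$ on $K$. Then, for large $n$, $u_n$ satisfies
\[
M(x,R)\le C(N)(R/r)^\kappa M(x,r),\qquad M(x,r)\ge cr^\kappa\qquad(x\in K,\ 0<r\le R\le r_0/2).
\]
\end{lemma}

\begin{proof}
For $u_n$ put $\tau=\lambda_nr^2H^{-1/2}$ and $\widetilde\cN=rH'/(2H)$. Consider radii at which $H>0$, $\tau\le1$ and $\cN\le\kappa$. Since $\Delta|u_n|\ge-\lambda_n$, both $\fint_{B_r}|u_n|$ and $M(x,r/2)$ are at most $C\sqrt H$. Testing the equation with $u_n$ thus gives $\widetilde\cN\ge\cN-C\tau$. By \eqref{stat} with radial fields and the Cauchy--Schwarz inequality,
\[
rD'\ge2r^{3-N}\int_{\pa B_r}|\pa_ru_n|^2-C\lambda_nr^2\sqrt D\ge2\widetilde\cN^2H-C\lambda_nr^2\sqrt D .
\]
Therefore
\begin{equation}\label{alm}
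r\cN'\ge2\widetilde\cN(\widetilde\cN-\cN)-C\tau\ge2(\widetilde\cN-\kappa)^+-C\tau .
\end{equation}
There is $\eta>0$ such that $\cN(x,r_0)\le\kappa-2\eta$ on $K$ for large $n$. Let $(r_1,r_0]$ be the largest interval on which the three conditions above hold and $C\int_r^{r_0}\tau\,ds/s\le\eta$. On it
\[
\cN(r)+2\int_r^{r_0}(\widetilde\cN-\kappa)^+\frac{ds}s\le\kappa-\eta,\qquad\text{hence}\qquad H(R)\le e^2(R/r)^{2\kappa}H(r).
\]
So $\tau\le C\lambda_nr^{2-\kappa}$. For large $n$ all the conditions hold with a margin, and $r_1=0$. The bounds for $M$ follow from those for $H$.
\end{proof}

\section{Limit profiles of low frequency}\label{s:lim}

We first show that a group does not feel competitors which disappear in the limit. For positive solutions without grouping, results of this kind are due to Dancer, Wang and Zhang \cite{DWZ}.

\begin{lemma}\label{one}
Let $u_n$ be admissible, with $\beta_n\to\infty$ and limit $u=u^h\in\cL(\Omega)$. If $\cN(x_0,0^+)<2$, then $\beta_n\nabla W(u_n)$ is uniformly bounded near $x_0$, and $u$ is harmonic near $x_0$.
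\end{lemma}

\begin{proof}
Lemma \ref{doub} applies on a small closed ball $K$ about $x_0$. Suppose that $\beta_n|\nabla W(u_n(x_n))|\to\infty$ with $x_n\in K$. Then $z_n(x_n)>0$. Let $r_n$ be the largest $r\le r_0/2$ with $\sup_{B_r(x_n)}z_n\ge r^2$. Since $z_n\to0$, we have $r_n\to0$, and $\mu_n:=M(x_n,r_n)\ge cr_n^\kappa\gg r_n^2$. Hence $v_n=(u_n)_{x_n,r_n}$ is admissible in $\R^N$, with a limit $v=v^h\not\equiv0$. This limit is harmonic or belongs to $\cL(\R^N)$; in both cases $v\ne0$ a.e.

The function $\zeta_n=r_n^{-2}z_n(x_n+r_n\,\cdot)$ has supremum $1$ in $B_1$, is at most $9$ in $B_3$, and satisfies
\[
\Delta\zeta_n\ge c\Lambda_n|v_n^h|^{p+1}\zeta_n^p-d\lambda_n,\qquad\Lambda_n=\beta_n\mu_n^{p+1}r_n^{2p}.
\]
The mean value inequality gives $\int_{B_2}\zeta_n\ge c$, so $\liminf\int_{B_2}|v_n^h|^{p+1}\zeta_n^p>0$. Testing with a cut-off, we find that $\Lambda_n$ is bounded. But $\beta_n|\nabla W(u_n(x_n))|\le C\Lambda_n$ by \eqref{z}, a contradiction. Finally, $\Delta u$ is bounded near $x_0$ and vanishes outside a null set.
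\end{proof}

A \emph{wall} is a map $a(x\cdot\nu-t)^++b(x\cdot\nu-t)^-$, with $|\nu|=1$, $a\in X_h$, $b\in X_k$, $h\ne k$ and $|a|=|b|>0$. A \emph{model} is a wall or a nonzero affine map into one $X_h$.

\begin{proposition}\label{class}
If $u\in\cL(\R^N)$ and $|u|\le C(1+|x|)^\gamma$ with $\gamma<3/2$, then $u$ is a model.
\end{proposition}

\begin{proof}
All frequencies of $u$ are at most $\gamma$. If only one group is nontrivial, then $u$ is harmonic by Lemma \ref{one}, hence affine.

Suppose next that $u$ is homogeneous, with at least two nontrivial groups. For $\xi\in X_h$ the function $\xi\cdot u$ is harmonic where it is nonzero. Its nodal domains on the sphere thus have first eigenvalue at most $\gamma(\gamma+N-2)$. By Theorem B exactly two groups are nontrivial, and no such $\xi\cdot u$ changes sign. A linear space of functions none of which changes sign has dimension at most one. So $u=a\,\omega^++b\,\omega^-$, with unit vectors $a,b$ in different groups and a continuous scalar function $\omega$.

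We show that $u$ is a wall, by descending induction on the dimension of the space $S$ of translations which leave $u$ invariant. If $\dim S=N-1$, then $u$ is linear on each side of $S$, and stationarity makes the two slopes equal. Let $\dim S\le N-2$. A blow-up at a zero $y\notin S$ is invariant under $S+\R y$, so it is a model. It takes values in the two rays through $a$ and $b$, so the corresponding blow-up of $\omega$ is a nonzero linear function $l$.

Let $B$ be a ball with $\overline B\cap S=\emptyset$, and let $\omega_0$ be the harmonic replacement of $\omega$ in $B$. Put $\Psi(t)=(1-\eta)t^+-t^-$. If $\omega<\omega_0$ somewhere, then for small $\eta>0$ the function $\Psi(\omega)-\omega_0-\eta|x|^2$ has an interior minimum point $y$. Since $\Psi(\omega)$ is harmonic where $\omega\ne0$, we have $\omega(y)=0$, and hence
\[
\Psi(\omega(y+x))+\Psi(\omega(y-x))\ge-C|x|^2 .
\]
As $M(y,r)\ge cr^\gamma$, blowing up at $y$ gives $-\eta|l|\ge0$, which is absurd. The case $\omega>\omega_0$ is symmetric. Thus $\omega$ is harmonic outside the polar set $S$, hence everywhere, and it is linear.

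In general, if $u$ has no zero then it is harmonic and affine. If $u(y)=0$, the homogeneous case gives $\cN(y,0^+)=\cN(y,\infty)=1$. So $u$ is homogeneous about $y$, and is a model.
\end{proof}

\begin{corollary}\label{sing}
For $u\in\cL(\Omega)$, the set $\Sigma=\{x:\cN(x,0^+)\ge3/2\}$ is closed in $\Omega$ and has Hausdorff dimension at most $N-2$. We have $M(x,r)\le Cr^{3/2}$ for small $r$, locally uniformly in $x\in\Sigma$. All blow-ups at points outside $\Sigma$ are models.
\end{corollary}

\begin{proof}
The function $\cN(\cdot,0^+)$ is upper semicontinuous, and a homogeneous element of $\cL(\R^N)$ depending on one variable has degree at most one. Federer's reduction principle \cite[Appendix A]{Si1} gives the dimension bound. The rest follows from $rH'=2\cN H$ and Proposition \ref{class}.
\end{proof}

\section{Flat interfaces}\label{s:flat}

\subsection{Persistence of flatness}
Write $x=(x',x_N)$ and $\Pi=\{x_N=0\}$, and let $\nabla'$ be the gradient in $x'$. After relabelling the groups, we call a sequence \emph{flat} if it is admissible in $\R^N$, $\beta_n\to\infty$, and its limit is
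\[
\ell=a\,x_N^++b\,x_N^-,\qquad a\in X_1,\quad b\in X_2,\quad|a|=|b|=1 .
\]
Some entries of $a$ and $b$ may vanish. We define the interface $\Gamma$ of a solution and its width $\rho$ by
\[
\Gamma=\{|u^1|=|u^2|\},\qquad\beta\rho(x)^2M(x,\rho(x))^{2p}=1 .
\]
The function $\rho$ is $1$-Lipschitz. Along a flat sequence, $\rho\to0$ locally uniformly and $\Gamma\to\Pi$ locally in the Hausdorff distance. We omit the index $n$ from these objects.

\begin{lemma}\label{pers}
Let $u_n$ be flat, and let $x_n\in\Gamma$ and $r_n\ge\rho(x_n)$ be bounded. Then $v_n=(u_n)_{x_n,r_n}$ is admissible in $\R^N$. Its coupling is at least $1$, and its forcing parameter is $O(\lambda_nr_n^\alpha)$ for every $\alpha<1$. Up to a subsequence:
\begin{itemize}
\item[($i$)] if $r_n/\rho(x_n)\to\infty$, then $v_n$ is flat after a rotation;
\item[($ii$)] if $r_n/\rho(x_n)$ is bounded, then so is the coupling, and $v_n$ converges in $C^1_{\loc}$ to an entire solution $U$ of at most linear growth, with $U^1,U^2\not\equiv0$.
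\end{itemize}
\end{lemma}

\begin{proof}
All frequencies of $\ell$ are at most $1$, so Lemma \ref{doub} applies with every $\kappa\in(1,2)$. This gives the admissibility, the bounds on the parameters and the linear growth of the limits. In case ($i$) the limit is a model $v$ with $|v^1(0)|=|v^2(0)|$, by Proposition \ref{class}. Consider
\[
\chi_n(r)=\min_{h=1,2}\ \sup_{B_r(x_n)}|u_n^h|\big/M(x_n,r).
\]
For $v$ this ratio is $1$ if $v$ is a wall between the groups $1$ and $2$ (which must pass through $0$), and is $0$ otherwise. Hence, for any fixed $T$, there is $K$ such that $\chi_n\ne1/2$ on $[K\rho(x_n),T]$ for large $n$. Since $\chi_n$ is continuous and $\chi_n(T)\to1$, it exceeds $1/2$ on this interval. Both conclusions follow.
\end{proof}

By ($i$), $M(x,2r)/M(x,r)$ is close to $2$ when $n$ and $r/\rho(x)$ are large. So, given $\eta,T>0$, for large $n$ we have
\begin{equation}\label{slope}
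C^{-1}(R/r)^{1-\eta}\le\frac{M(x,R)}{M(x,r)}\le C(R/r)^{1+\eta}\qquad(x\in\Gamma\cap B_T,\ \rho(x)\le r\le R\le T).
\end{equation}

\subsection{The linearized system}
Set
\[
c_i=p\beta V_i(u)|u_i|^{p-1}\ge0,\qquad c_{ij}=c_{ji}=(p+1)\beta a_{ij}\phi(u_i)\phi(u_j),
\]
with $c_i=0$ on $\{u_i=0\}$ if $p<1$. With $z$ as in \eqref{z}, we have $|c_{ij}|\le C\beta|u|^pz^p$. For a unit vector $e$, the derivative $w=\pa_eu_i$ solves
\begin{equation}\label{lin}
\Delta w=c_iw+F-\pa_ef_i,\qquad F=\sum_jc_{ij}\pa_eu_j,
\end{equation}
everywhere if $p\ge1$, and in $\{u_i\ne0\}$ if $p<1$.

\begin{lemma}\label{linest}
For every $p>0$,
\begin{gather}
\int_{B_{r/2}}\big(|\nabla w|^2+c_iw^2\big)\le C\int_{B_r}\big(r^{-2}w^2+r^2F^2+\lambda^2\big),\label{cacc}\\
\sup_{B_{r/2}}|w|\le C\Big(\fint_{B_r}w^2\Big)^{1/2}+Cr^2\sup_{B_r}|F|+Cr\lambda.\label{sup}
\end{gather}
Suppose that, along a sequence of solutions, $w_n/\delta_n$ is bounded in $L^2_{\loc}$, $F_n/\delta_n\to0$ in $L^2_{\loc}$ and $\lambda_n/\delta_n\to0$. Then $w_n/\delta_n$ subconverges, weakly in $H^1_{\loc}$ and strongly in $L^2_{\loc}$, to a function whose modulus is subharmonic.
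\end{lemma}

\begin{proof}
Let $\chi$ be $C^1$ and nondecreasing with $\chi(0)=0$, and let $\psi\ge0$ be a test function. Take the difference quotient $D_t$ of the $i$-th equation, write
$D_t(V_i\phi(u_i))=V_i(\cdot+te)D_t\phi(u_i)+\phi(u_i)D_tV_i$,
and test with $\chi(D_tu_i)\psi$. The first term has a sign, so Fatou's lemma gives
\[
\int(\nabla w+f_ie)\cdot\nabla(\chi(w)\psi)+\int c_iw\chi(w)\psi\le-\int F\chi(w)\psi .
\]
The choice $\chi(t)=t$ gives \eqref{cacc}. Approximating $\chi(t)=\pm(\pm t-k)^+$, $k\ge0$, we obtain the Caccioppoli inequalities on level sets, and De Giorgi's iteration gives \eqref{sup}. The limit $\hat w$ of $w_n/\delta_n$ satisfies $\int\chi(\hat w)\nabla\hat w\cdot\nabla\psi\le0$ for every such $\chi$ which is bounded and Lipschitz. We let $\chi$ tend to the sign function.
\end{proof}

Let $\pi_\nu$ denote the projection onto $\nu^\perp$. For unit vectors with $\nu\cdot\tilde\nu\ge0$ and $\zeta\in\R^N$,
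\begin{equation}\label{dir}
|\zeta||\nu-\tilde\nu|\le C\big(|\pi_\nu\zeta|+|\pi_{\tilde\nu}\zeta|\big),\qquad|\pi_\nu\zeta-\pi_{\tilde\nu}\zeta|\le2|\zeta||\nu-\tilde\nu| .
\end{equation}
Suppose that $\nu_n$ is parallel to $(\delta_n\xi_n,1)$, with $\delta_n\to0$ and $\xi_n\to\xi\in\R^{N-1}$. If $\nabla v_n$ is bounded and $\nabla'v_n\to0$ in $L^2_{\loc}$, then
\begin{equation}\label{tilt}
\delta_n^{-1}\pi_{\nu_n}\nabla v_n=\big(\delta_n^{-1}\nabla'v_n-\pa_Nv_n\,\xi,\ 0\big)+o(1)\quad\text{in }L^2_{\loc}.
\end{equation}

We now linearize the reflection law. Let $\cT$ be the set of $\psi\in C_c^\infty(\R^N)$ with $\pa_N\psi=0$ near $\Pi$. Any test function $\psi$ which is even in $x_N$ is a limit of elements of $\cT$, with second derivatives bounded and converging a.e. It suffices to take $\psi+\zeta(x_N/t)(\psi(x',0)-\psi)$, with a cut-off $\zeta$ and $t\to0$.

\begin{lemma}\label{flux}
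Let $v_n$ be flat, $\delta_n\to0$ and $\lambda_n=o(\delta_n)$. Let $J$ contain all $i$ with $\ell_i\not\equiv0$. Assume that $\nabla'v_{i,n}/\delta_n\rightharpoonup w_i$ in $L^2_{\loc}(\R^N)$ and in $H^1_{\loc}(\R^N\setminus\Pi)$ for $i\in J$, and that on every ball
\begin{equation}\label{negl}
\big(\|\nabla v_{i,n}\|_\infty+\|\beta_nW_i(v_n)\|_\infty\big)\|\nabla'v_{i,n}\|_{H^1}=o(\delta_n)\qquad\text{for }i\notin J .
\end{equation}
Then the even part in $x_N$ of $g=\sum_{i\in J}\pa_N\ell_i\,w_i$ is harmonic in $\R^N$.
\end{lemma}

\begin{proof}
Subscripts on $\psi$ denote derivatives. For $\psi\in\cT$ and $\sigma<N$, take $Y=\psi_\sigma e_N$ in \eqref{stat}, and integrate by parts in $x_\sigma$ the terms containing $|\pa_Nv|^2$ and $W$. Dropping $n$, we get
\[
\sum_i\int\Big[\big(\pa_Nv_i\,\pa_N\pa_\sigma v_i-\beta W_i\,\pa_\sigma v_i\big)\psi_N-\pa_Nv_i\,\nabla'v_i\cdot\nabla'\psi_\sigma+\tfrac12|\nabla'v_i|^2\psi_{\sigma N}\Big]=O(\lambda).
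\]
On the support of $\psi_N$ we have $\nabla v\to\nabla\ell$ and $\beta\nabla W\to0$ uniformly. Dividing by $\delta_n$ gives $\int(\pa_Ng_\sigma\,\psi_N-g\cdot\nabla'\psi_\sigma)=0$, where $g_\sigma$ is the $\sigma$-th entry of $g$. Like each $w_i$, the field $g$ is curl-free in $x'$. Hence $\int g\,\Delta\psi=0$ for $\psi\in\cT$, and then for all even $\psi$.
\end{proof}

\section{One-dimensional symmetry of entire solutions}\label{s:ent}

In this section we prove Theorem \ref{entire}. We may assume $\gamma\ge1$ and $U\not\equiv0$. When $\lambda=0$, the inequality $\widetilde\cN\ge\cN$ and the first inequality in \eqref{alm} hold without restriction. So $\cN(0,\cdot)$ is nondecreasing, it is at most $\gamma$, and the doubling estimate of Lemma \ref{doub} holds at the origin for all radii, with $\kappa=\gamma$. By Proposition \ref{class}, $U_{0,R_n}$ converges to a model for some $R_n\to\infty$.

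If the model is affine, Lemma \ref{one} gives $|\Delta U|\le CR_n^{\gamma-2}$ in $B_{cR_n}$. Then $\Delta U=\nabla W(U)=0$, which is case (a). Otherwise a bounded translation, a rotation and a normalization make the sequence flat. Passing to a sufficiently sparse subsequence, we see that Lemma \ref{pers} applies to $U_{x_n,r_n}$ for \emph{arbitrary} $x_n\in\Gamma$ and $r_n\ge\rho(x_n)$.

\subsection{Decay of the excess at infinity}
For $x\in\Gamma$ put
\[
\Theta(x,r)=r^2M(x,r)^{2p},\qquad e(x,r)=\min_{|\nu|=1}\|\pi_\nu\nabla U_{x,r}\|_{L^2(B_1)} .
\]
Thus $\Theta$ is the coupling of $U_{x,r}$.

\begin{lemma}\label{meso}
There is $\theta\in(0,\min\{1,1/p\})$ such that $e(x,r)\le C\Theta(x,r)^{-\theta}$ for $x\in\Gamma$ and $r\ge\rho(x)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the interaction is polynomially small.} Consider a flat sequence $v_n$ with $f=0$, on a fixed ball. By Theorem A, if $|v_n(y)|\ge t$, then $|v_n^h|\ge ct$ in $B_{ct^2}(y)$ for some $h$. Applying Lemma \ref{decay} twice we get, in a smaller ball,
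\[
z_n\le C(t^{-p-5}/\beta_n)^{1/p},\qquad\beta_nz_n^p\le Ct^{-p-5}(t^{-p-5}/\beta_n)^{1/p}.
\]
Use \eqref{L1} on $\{|v_n|<t\}$, and take for $t$ a small negative power of $\beta_n$. For some $\theta$ as in the statement, depending only on $p$ and with $(2p+2)\theta\le1/4$, we obtain
\begin{equation}\label{poly}
\beta_n|v_n||\nabla W(v_n)|=O(\beta_n^{-\theta})\text{ in }L^1_{\loc},\qquad z_n+|\Delta v_n|=O(\beta_n^{-\theta})\text{ in }L^\infty_{\loc}(\R^N\setminus\Pi).
\end{equation}
Here $z_n$ refers to the group which dominates in the half-space considered.

\step{Step 2: choice of a scale.} The function $\delta(t)=\sup\{e(x,r):x\in\Gamma,\ \Theta(x,r)\ge t\}$, $t\ge1$, is bounded and tends to $0$, by Lemma \ref{pers}. If $t^\theta\delta(t)$ is unbounded, choose $t_n\to\infty$ with
\[
t_n^\theta\delta(t_n)\ge\tfrac12\sup_{1\le t\le t_n}t^\theta\delta(t)\to\infty .
\]
Put $\delta_n=\delta(t_n)$, and choose $x_n,r_n$ with $\beta_n:=\Theta(x_n,r_n)\ge t_n$ and $e(x_n,r_n)\ge\delta_n/2$. Rotate $v_n=U_{x_n,r_n}$ so that it is flat and $e_N$ is the minimizing direction in $B_1$. The errors in \eqref{poly} are $o(\delta_n)$.

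For fixed $s>0$ and bounded points $y_n$ of the interface of $v_n$, the coupling of $(v_n)_{y_n,s}$ is $(1+o(1))\beta_ns^{2p+2}$. So the excess of $v_n$ in $B_s(y_n)$ is at most $4\delta_n\max\{1,s^{-1/4}\}$ for large $n$. We compare the minimizing directions along dyadic chains of balls, using \eqref{dir}. For $w_n=\nabla'v_n/\delta_n$ this gives
\[
\limsup_n\fint_{B_R}|w_n|^2\le C(1+\log R)^2,\qquad\limsup_n\fint_{B_s(y)}|w_n|^2\le Cs^{-1/2}
\]
for $R\ge1\ge s$, locally uniformly in $y\in\Pi$. By \eqref{poly}, $w_n\to w$ in $H^1_{\loc}(\R^N\setminus\Pi)$, $w$ is harmonic there, and in each half-space only the entries of the dominant group can be nonzero. The second bound excludes concentration on $\Pi$, so $w_n\to w$ in $L^2_{\loc}(\R^N)$. Lemma \ref{flux} applies with $J=\{1,\dots,d\}$.

\step{Step 3: two more conservation laws.} Let $\psi\in\cT$ and $\sigma<N$. For $i,k\in I_1$, \eqref{poly} gives
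\[
\int(v_i\nabla v_k-v_k\nabla v_i)\cdot\nabla\psi_\sigma=o(\delta_n).
\]
Integrate by parts in $x_\sigma$ the term containing $\psi_{\sigma N}$, and divide by $\delta_n$. For $\omega=a_iw_k-a_kw_i$, which is curl-free in $x'$, we obtain
\[
0=\int_{\{x_N>0\}}\big[(\omega-x_N\pa_N\omega)\psi_N+x_N\,\omega\,\Delta'\psi\big]=\int_{\{x_N>0\}}\omega\,\Delta(x_N\psi).
\]
So the odd extension of $\omega$ is harmonic. It has logarithmic growth, hence it vanishes. The same argument applies to $I_2$, and therefore $w_i=\pa_N\ell_i\,g$ for all $i$.

Next we add \eqref{stat} with $Y=x_N\psi_\sigma e_N$ to the equation tested with $v\psi_\sigma$. The terms $|\pa_Nv|^2\psi_\sigma$ cancel, and
\[
\int\Big[\big(v\cdot\pa_Nv-x_N|\pa_Nv|^2\big)\psi_{\sigma N}+\sum_i(v_i-2x_N\pa_Nv_i)\nabla'v_i\cdot\nabla'\psi_\sigma\Big]=o(\delta_n).
\]
Since $\ell=x_N\pa_N\ell$, the same passage to the limit gives $\int g\,\Delta(x_N\psi)=0$. So the odd part of $g$ is harmonic, as is the even part, and $g$ is a constant $\xi$. By \eqref{tilt}, $e(x_n,r_n)=o(\delta_n)$, a contradiction.
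\end{proof}

\subsection{Asymptotics and signs}
Let $x\in\Gamma$, let $\Theta=\Theta(x,r)$ be large, and let $\nu$ be the minimizing direction, pointing towards the first group. On each of the sets $\{y\in B_1:\pm y\cdot\nu>1/32\}$, the map $U_{x,r}$ is harmonic up to an error $O(\Theta^{-\theta})$ in $C^1$, by \eqref{poly}. The Hessian of a harmonic function is controlled by its derivatives orthogonal to $\nu$. So, by Lemma \ref{meso}, on
\[
D^\pm=\{y\in B_{1/2}:\pm y\cdot\nu>1/16\}
\]
the gradient of $U_{x,r}$ has oscillation $O(\Theta^{-\theta})$, while its norm is close to $1$. The sets $x+rD^\pm$ for the radii $r$ and $2r$ overlap, and $\Theta(x,2r)\ge4\Theta(x,r)$. Summing over dyadic radii, we find matrices $A^\pm\ne0$ with
\[
|\nabla U-A^\pm|\le C\Theta^{-\theta}|A^\pm|\quad\text{in }x+rD^\pm .
\]
They do not depend on $(x,r)$, because two dyadic chains overlap at large radii. Since $U_{x,r}$ approaches the set of walls, after a rotation $A^+=a\otimes e_N$ and $A^-=-b\otimes e_N$, with $a\in X_1$, $b\in X_2$ and $|a|=|b|$. It follows that $\rho$ is bounded above and below on $\Gamma$, and that
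\begin{equation}\label{unif}
U(x+ry)/r\to a\,y_N^++b\,y_N^-\quad\text{as }r\to\infty,\text{ locally uniformly in $y$, uniformly in }x\in\Gamma.
\end{equation}
Let $\dd=\dist(\cdot,\Gamma)$ and $\Omega^\pm=\{\pm(|U^1|-|U^2|)>0\}$. If $y\in\Omega^\pm$ is far from $\Gamma$ and $x$ is a nearest point of $\Gamma$, then $y-x$ is almost parallel to $\pm e_N$, and $y\in x+4\dd(y)D^\pm$. Using elliptic estimates near $\Gamma$, we conclude that
\begin{equation}\label{asym}
|U|\le C(1+\dd),\qquad|\nabla U-A^\pm|\le C(1+\dd)^{-\theta}\ \text{ in }\Omega^\pm .
\end{equation}
By Lemma \ref{decay}, the components outside the dominant group tend to $0$ as $\dd\to\infty$.

Change the signs of the components so that $a_i,b_i\ge0$, and put $\cA=\{i:a_i>0\}$, $\cB=\{j:b_j>0\}$. We claim that \emph{all $U_i$ are nonnegative, and $U_i\equiv0$ for $i\notin\cA\cup\cB$.} Let $z=U_i^-$, or $z=U_i^+$ with $i\notin\cA\cup\cB$. Then $\Delta z\ge V_iz^p$. Integrating \eqref{asym} from the nearest point of $\Gamma$ gives $z\le C(1+|x|)^{1-\theta}$. Suppose that $z\not\equiv0$, and put $Z(R)=\sup_{B_R}z$. Choose $R_n\to\infty$ such that $Z(R)R^{\theta/2-1}$ attains its maximum over $[R_n,\infty)$ at $R_n$. Then $z_n=z(R_n\,\cdot)/Z(R_n)$ converges in $L^1_{\loc}$ to a subharmonic function of growth $1-\theta/2$, which is nonzero by the mean value inequality. On compact subsets of an open half-space,
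\[
\Delta z_n\ge cR_n^{p+3}Z(R_n)^{p-1}z_n^p,
\]
and the coefficient diverges because $c\le Z(R_n)\le CR_n$. So the limit vanishes in a half-space, contrary to Lemma \ref{PL}. The claim is proved.

\subsection{Sliding}
Fix a unit vector $\tau$ with $\tau_N>0$. For $t>0$ put $U^t=U(\cdot+t\tau)$ and
\[
\varphi_i=U_i-U_i^t\quad(i\in\cA),\qquad\varphi_j=U_j^t-U_j\quad(j\in\cB).
\]
By \eqref{asym} there is $L$ such that $\pa_\tau U_i\ge c$ on $\{U_i\ge L\}$ and $\pa_\tau U_j\le-c$ on $\{U_j\ge L\}$. Hence
\begin{equation}\label{lev}
\varphi_i\le-ct\ \text{ on }\{U_i\ge L\},\qquad\varphi_j\le-ct\ \text{ on }\{U^t_j\ge L\}.
\end{equation}
Thus, for $k\in\cA\cup\cB$, $\varphi_k>0$ implies $U_k,U_k^t<L$. In particular $\varphi_k^+$ is bounded and tends to $0$ as $\dd\to\infty$. If $y\in O_{ij}:=\{\varphi_i>0,\ \varphi_j>0\}$, then both $y$ and $y+t\tau$ lie in a strip $S=\{\dd\le L'\}$ independent of $t$. The equations give
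\begin{equation}\label{coop}
\Delta\varphi_i^+\ge-C\sum_{j\in\cB}(U_iU_j^t)^p\varphi_j^+\mathbf 1_{O_{ij}},\qquad\Delta\varphi_j^+\ge-C\sum_{i\in\cA}(U_iU_j^t)^p\varphi_i^+\mathbf 1_{O_{ij}} .
\end{equation}

\emph{There is $\eta>0$, independent of $t$, such that all $\varphi_k$ are nonpositive whenever $U_iU_j^t\le\eta$ on every $O_{ij}$.} To see this, let $\mu=\sup\varphi_k^+$ be the largest of the suprema, and suppose $\mu>0$. A maximizing sequence stays at bounded distance from $S$. Since $\varphi_k^+$ is Lipschitz, and subharmonic outside $S$, the mean value inequality on balls touching $S$ shows that $\sup_S\varphi_k^+=\mu$. By \eqref{unif} there is a fixed $R$ such that $\varphi_k^+$ vanishes on a quarter of $B_R(y)$, for every $y\in S$. The mean value inequality and \eqref{coop} give $\mu\le\frac34\mu+C\eta^p\mu$, which is false for small $\eta$.

For large $t$ the sets $O_{ij}$ are empty, by \eqref{unif}. Let $t_*$ be the infimum of the $t_0>0$ such that all $\varphi_k\le0$ for every $t\ge t_0$, and suppose that $t_*>0$. Then there are $t_n\uparrow t_*$, indices $i,j$ and points $y_n\in O_{ij}\subset S$ with $U_i(y_n)\ge\eta/L$. The translates $U(y_n+\cdot)$ converge to a solution $\hat U$. Its differences $\hat\varphi_k$ at $t=t_*$ are nonpositive, $\hat\varphi_i(0)=0$ and $\hat U_i(0)>0$. In the component $O$ of $\{\hat U_i>0\}$ containing $0$,
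\[
\Delta\hat\varphi_i\ge V_i(\hat U)\big(\hat U_i^p-(\hat U_i^{t_*})^p\big)=c(y)\hat\varphi_i
\]
with $c$ locally bounded. So $\hat\varphi_i\equiv0$ in $O$, and $\hat U_i\le L$ in $O$ by \eqref{lev}. Then $\hat U_i\mathbf 1_O$ is a bounded subharmonic function vanishing on a quarter of $B_R(y)$, for each $y$ and all large $R$. It is therefore zero, a contradiction.

Thus $t_*=0$. Each component is monotone in every direction $\tau$ with $\tau_N>0$, so it depends only on $x_N$. It is convex by the equation, and \eqref{asym} gives its slope. Theorem \ref{entire} is proved. \qed

\begin{remark}\label{profile}
In case (b), $U_k'\ne0$ on the interval $J_k=\{U_k>0\}$. If $p\ge1$ then $J_k=\R$, by uniqueness for the ODE. If $p<1$, $J_k$ can be a half-line. Since $U_k$ is not affine, $V_k(U)>0$ somewhere in $J_k$, and by monotonicity $V_k(U)>0$ on $\R\setminus J_k$. The intervals of one group are nested, so each $J_k$ meets the largest interval of the other group.
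\end{remark}

\section{Decay of the excess down to the width of the interface}\label{s:tilt}

Let $u_n$ be flat. If $p>1$, a very small component is almost harmonic on balls much larger than $\rho$, and its gradient need not be normal to the interface. To account for this, put
\[
\rho_i(x)=\sup\{r\le1:\ \beta r^2M(x,r)^{p+1}M_i(x,r)^{p-1}\le1\}\quad\text{if }p>1,\qquad\rho_i=\rho\quad\text{if }p\le1 .
\]
These functions are $1$-Lipschitz. For $x\in\Gamma$ and $r\ge\rho(x)$ define the weighted excess
\[
E(x,r)=\min_{|\nu|=1}\sum_i\min\Big\{1,\frac r{\rho_i(x)}\Big\}\,\|\pi_\nu\nabla(u_{x,r})_i\|_{L^2(B_1)} .
\]
In what follows centres and radii are bounded and $n$ is large. By Lemma \ref{pers} and Theorem \ref{entire}, every limit of the $u_{x,r}$ is one-dimensional and has a component which is nonconstant in $B_1$. By compactness, $E\le C$, and there is always an index $i$ with $\rho_i(x)\le Cr$ and $\|\nabla(u_{x,r})_i\|_{L^2(B_1)}\ge c$. So \eqref{dir} shows that the minimizing directions, suitably oriented, satisfy
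\begin{equation}\label{chain}
|\nu_{x,r}-\nu_{y,s}|\le C_K\big(E(x,r)+E(y,s)\big)\qquad\text{if }B_r(x)\subset B_s(y),\ s\le Kr .
\end{equation}

\begin{proposition}\label{fine}
For $\alpha\in(0,1)$ and $T>0$ there is $C$ such that, for large $n$,
\[
E(x,r)\le Cr^\alpha\qquad\text{for }x\in\Gamma\cap B_T,\ \rho(x)\le r\le T .
\]
\end{proposition}

The proof occupies the rest of the section.

\subsection{Blow-up analysis}
Let $\Xi_n<\infty$ be the supremum of $E(x,r)\big((2T-|x|)/r\big)^\alpha$ over $x\in\Gamma$ and $\rho(x)\le r\le2T-|x|$. Suppose that $\Xi_n\to\infty$, and take $(x_n,r_n)$ achieving half of the supremum. Then $r_n/(2T-|x_n|)\to0$. Put $\delta_n=E(x_n,r_n)$ and $v_n=(u_n)_{x_n,r_n}$, rotated so that $e_N$ is the minimizing direction in $B_1$.

From now on $\beta_n$, $\lambda_n$, $\Gamma$, $E$ and the rescaled radii $\rho$, $\rho_i$ refer to $v_n$. The limit $U$ of $v_n$ is one-dimensional. Hence $\delta_n\to0$, and $U$ depends only on $x_N$. Since $\delta_n\ge c\,\Xi_nr_n^\alpha$, we have $\lambda_n=o(\delta_n)$. By the choice of $(x_n,r_n)$,
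\begin{equation}\label{env}
E(y,s)\le3\delta_ns^\alpha\qquad\text{for bounded }y\in\Gamma,\text{ bounded }s\ge\rho(y),\text{ and large }n .
\end{equation}
Put $w_{i,n}=\nabla'v_{i,n}/\delta_n$ and $L_i=\rho_i(0)$. Let $J$ be the set of $i$ for which $L_i$ stays bounded; we may assume that $L_i\to\infty$ for $i\notin J$. The set $J$ contains all $i$ with $U_i\not\equiv0$, and all indices if $p\le1$. From \eqref{chain} and \eqref{env}, for $R\ge1$,
\begin{equation}\label{grow}
\limsup_n\fint_{B_R}|w_{i,n}|^2\le CR^{2\alpha}\ \ (i\in J),\qquad\limsup_n\fint_{B_R}\Big|\frac{w_{i,n}}{L_i}\Big|^2\le CR^{2\alpha-2}\ \ (i\notin J).
\end{equation}
For $i\in J$ let $w_i$ be the weak limit of $w_{i,n}$. Statements about subharmonicity below refer to each of the $N-1$ scalar entries.

Let $i\notin J$, so that $p>1$. By \eqref{slope}, $M(0,L_i)\ge cL_i^{p/(p+1)}$. The definition of $\rho_i$ then gives $\beta_n|v_{i,n}|^{p-1}\le CL_i^{-p-2}$ in $B_{L_i}$. As $\beta_n\ge1$, locally uniformly
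\[
|v_{i,n}|+\beta_n|W_i(v_n)|+\sum_j|c_{ij}|=o(1/L_i).
\]
So the terms $c_{ji}w_{i,n}$ and $c_{ij}w_{j,n}$ tend to $0$ in $L^2_{\loc}$ for all $j$. By Lemma \ref{linest}, $w_{i,n}/L_i$ is bounded in $H^1_{\loc}$ and its limit has subharmonic modulus. By \eqref{grow} this limit is zero:
\begin{equation}\label{free}
w_{i,n}/L_i\to0\quad\text{in }L^2_{\loc}\qquad(i\notin J).
\end{equation}
Moreover the local $C^1$ and $H^2$ norms of $v_{i,n}$ are at most $o(1/L_i)+C\lambda_n$. The left-hand side of \eqref{negl} is thus at most $o(1/L_i)\,\delta_nL_i+o(\lambda_n)$, and \eqref{negl} holds.

We shall prove that, for some $\xi\in\R^{N-1}$,
\begin{equation}\label{goal}
w_{i,n}\to\pa_NU_i\,\xi\quad\text{in }L^2_{\loc}\qquad(i\in J).
\end{equation}
By \eqref{tilt} and \eqref{free} this gives $\delta_n=E(0,1)=o(\delta_n)$, the desired contradiction.

\subsection{Bounded coupling}
After normalizing, $U$ is as in Theorem \ref{entire}(b). The $c_{ij}$ converge locally uniformly. By \eqref{cacc}, for $i\in J$ the convergence $w_{i,n}\to w_i$ is strong in $L^2_{\loc}$ and weak in $H^1_{\loc}$, and $c_i|w_{i,n}|^2$ is bounded in $L^1_{\loc}$. If $p<1$, this last bound forces $w_i=0$ a.e.\ on $\{U_i=0,\ V_i(U)>0\}$. Indeed, there $c_i\to\infty$ locally uniformly on $\{v_{i,n}\ne0\}$, while $w_{i,n}=0$ a.e.\ on $\{v_{i,n}=0\}$.

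Suppose that $U_i\equiv0$. If $p>1$, then $i\notin J$. If $p=1$, then $w_i$ solves $\Delta w_i=c_i(x_N)w_i$ with $c_i\not\equiv0$, and vanishes by Lemma \ref{liou}(a). If $p<1$, then $|w_i|$ is subharmonic and vanishes on a half-space, so $w_i=0$ by Lemma \ref{PL}. The remaining components satisfy the assumptions of Lemma \ref{liou}(b), by \eqref{lin}, Fatou's lemma and Remark \ref{profile}. This gives \eqref{goal}.

\subsection{Unbounded coupling}
Now $v_n$ is flat and $U=\ell$. Away from $\Pi$ the $c_{ij}$ tend to $0$ locally uniformly, and so does $c_i$ in $\{\ell_i\neq0\}$. By Lemma \ref{linest}, for $i\in J$ the convergence of $w_{i,n}$ is weak in $H^1_{\loc}(\R^N\setminus\Pi)$, $|w_i|$ is subharmonic there, and $w_i$ is harmonic in $\{\ell_i\ne0\}$. In particular Lemma \ref{flux} applies.

For $i\in J$ the functions $\rho_i$ converge locally uniformly to a finite limit $R_i$. We have $R_i=0$ on $\Pi$ if $p\le1$ or $\ell_i\not\equiv0$. By \eqref{chain} and \eqref{env}, the vectors $(\nu_{y,s}-e_N)/\delta_n$ have limits, for centres approaching a countable dense subset of $\Pi$ and dyadic $s$. As $s\to0$ these limits converge, with rate $s^\alpha$, to $(\xi(y),0)$, where $\xi$ is $\alpha$-H\"older continuous on $\Pi$. By \eqref{tilt} and \eqref{env},
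\begin{equation}\label{trace}
\limsup_n\fint_{B_s(y)}|w_{i,n}-\pa_N\ell_i\,\xi(y)|^2\le Cs^{2\alpha}\qquad\text{for }s\le1,\ y\in Z_i:=\Pi\cap\{R_i=0\}.
\end{equation}

\step{Case 1: $Z_i=\Pi$.} By \eqref{trace} there is no concentration on $\Pi$, and $w_{i,n}\to w_i$ in $L^2_{\loc}$. The mean value inequality in $B_{|x_N|}(x)$ gives
\[
|w_i(x)-\pa_N\ell_i(x)\,\xi(x')|\le C|x_N|^\alpha\quad\text{near }\Pi .
\]
This applies to all components which enter $g$. So $g$ is continuous, harmonic off $\Pi$, and equal to $\xi$ on $\Pi$. Its odd part is harmonic by reflection, and its even part by Lemma \ref{flux}. By \eqref{grow}, $g=\xi$ is constant. For each $i$ in the present case, $|w_i-\pa_N\ell_i\,\xi|$ is then subharmonic in both half-spaces, vanishes on $\Pi$ and grows at most like $|x|^\alpha$. It is zero by Lemma \ref{PL}.

\step{Case 2: $Z_i\ne\Pi$.} Then $p>1$ and $\ell_i\equiv0$, and we must show that $w_{i,n}\to0$. Put $\eps_n=\beta_n^{-1/(p-1)}$. Near each point of $\Pi\setminus Z_i$ we have $|v_{i,n}|\le C\eps_n$, by the definition of $\rho_i$, and hence $|c_{ij}|\le C\eps_n$. So Lemma \ref{linest} applies in $\R^N\setminus Z_i$. By \eqref{trace}, the convergence is strong in $L^2_{\loc}(\R^N)$ and $|w_i|\le C\dist(\cdot,Z_i)^\alpha$ near $Z_i$. Thus $|w_i|$ is subharmonic in $\R^N$.

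Suppose first that $\eps_n\le C\delta_n$. In one of the two half-spaces $V_i(\ell)\ge c|x_N|^{p+1}$. There, Lemma \ref{decay} gives $\limsup_n|v_{i,n}|/\delta_n\le C|x_N|^{-(p+3)/(p-1)}$, locally uniformly. The Caccioppoli inequality for $v_{i,n}$ and the mean value inequality for $|w_i|$ show that $w_i\to0$ uniformly as $|x_N|\to\infty$ in this half-space. Hence $w_i=0$ by Lemma \ref{PL}.

Suppose instead that $\delta_n=o(\eps_n)$. Then $\zeta_n=v_{i,n}/\eps_n$ satisfies
\[
\Delta\zeta_n=V_i(v_n)\phi(\zeta_n)+o(1),\qquad\nabla'\zeta_n\to0\ \text{ in }L^2_{\loc}.
\]
We claim that $\zeta_n$ is locally bounded. It is bounded in a ball centred on $\Pi$, hence in $L^2_{\loc}$ of a slab around $\Pi$. It is locally bounded in $\{V_i(\ell)>0\}$ by Lemma \ref{decay}. In the remaining open half-space, if there is one, $\beta_nV_i(v_n)\to0$, so $|\Delta\zeta_n|\le|\zeta_n|+o(1)$ locally. There, by Poincar\'e's inequality, the average $Y_n(x_N)$ of $\zeta_n$ against a bump function of $x'$ satisfies $|Y_n''|\le C|Y_n|+o(1)$, with error in $L^1_{\loc}$. Gronwall's lemma propagates the bound from the slab. So $\zeta_n$ is bounded in $L^2_{\loc}(\R^N)$, and the claim follows from $\Delta|\zeta_n|\ge-o(1)$.

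Thus $\zeta_n$ converges in $C^1_{\loc}$ to a solution $\zeta(x_N)$ of $\zeta''=V_i(\ell)\phi(\zeta)$. We have $\zeta\not\equiv0$ because $L_i$ is bounded, and by uniqueness for the ODE, $\zeta$ vanishes on no interval. In the limit, \eqref{lin} becomes $\Delta w_i=pV_i(\ell)|\zeta|^{p-1}w_i$, and Lemma \ref{liou}(a) gives $w_i=0$.

This proves \eqref{goal}, and with it Proposition \ref{fine}. \qed

\section{Proof of the uniform second order bounds}\label{s:proof}

\subsection{Estimates near a model}
The equation gives
\[
\nabla P=2\sum_i\big(D^2u_i-\Delta u_i\,\mathrm{Id}\big)\nabla u_i-2\sum_if_i\nabla u_i .
\]
Put $T_i=|(D^2u_i-\Delta u_i\,\mathrm{Id})\nabla u_i|$. For a constant unit vector $\nu$ and $w_i=\pi_\nu\nabla u_i$, we have $D^2u_i=\Delta u_i\,\nu\otimes\nu+O(|\nabla w_i|)$. Therefore
\begin{equation}\label{GT}
G_i\le C|\nabla w_i|,\qquad T_i\le C|\nabla u_i||\nabla w_i|+|\Delta u_i||w_i| .
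\end{equation}

\begin{proposition}\label{local}
Let $u_n$ be admissible in $\R^N$, with $\beta_n\to\infty$, and let its limit be a model. Then $|\nabla u_n|^2+\beta_nW(u_n)$ is bounded in $L^\infty_{\loc}$, $\nabla P_n$ is bounded in $L^q_{\loc}$ for $q<\infty$, and $G_n$ is bounded in $L^q_{\loc}$ for $q<q_*$.
\end{proposition}

\begin{proof}
If the model is affine, Lemma \ref{one} bounds $\beta_n\nabla W(u_n)$ in $L^\infty_{\loc}$, hence $u_n$ in $W^{2,q}_{\loc}$. So let $u_n$ be flat. We take $n$ large, drop it, and work in bounded sets. The exponent $\eta>0$ may change from line to line and can be made arbitrarily small. Define
\[
\dd(y)=\min_{x\in\Gamma}\max\{|x-y|,\rho(x)\},\qquad\dd_i=\max\{\dd,\rho_i\}\ \text{ if }p>1,\qquad\dd_i=\dd\ \text{ if }p\le1,
\]
and let $\bar y\in\Gamma$ attain the minimum. All these functions are $1$-Lipschitz.

\step{Step 1: volume near the interface.} No limit in Lemma \ref{pers} is harmonic in $B_1$. In case ($ii$) this is because $|U^1(0)|=|U^2(0)|\ne0$, by Remark \ref{profile}. So
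\[
\int_{B_r(x)}|\Delta u|\ge cr^{N-2}M(x,r)\ge cr^{N-1+\eta}\qquad(x\in\Gamma,\ r\ge\rho(x)).
\]
By \eqref{L1} and Vitali's lemma, $\{\dd\le r\}$ has locally measure at most $Cr^{1-\eta}$. Hence
\begin{equation}\label{vol}
\dd^{-s}\text{ is bounded in }L^1_{\loc}\text{ for every }s<1 .
\end{equation}

\step{Step 2: rough bounds.} Let $r=\dd(y)$ and fix a large $K$. If $r\le K\rho(\bar y)$, then $u_{\bar y,r}$ has bounded coupling. If $r>K\rho(\bar y)$, it is close to a wall, and by the minimality of $\bar y$ the point $(y-\bar y)/r$ is at distance almost $1$ from the plane of the wall. Then one group has size comparable to $M(\bar y,r)$ in $B_{7r/8}(y)$, and Lemma \ref{decay} applies to \eqref{z}. In both cases
\begin{equation}\label{rough}
|u|+r|\nabla u|+r^2\beta|\nabla W(u)|\le CM(\bar y,r)\le Cr^{1-\eta},\qquad r^2|c_{ij}|\le C\qquad\text{in }B_{r/2}(y).
\end{equation}
If instead $r=\dd_i(y)>\dd(y)$, the definition of $\rho_i$ gives $c_i+|c_{ij}|\le Cr^{-2}$ and $\beta|W_i|\le Cr^{-2}|u_i|$ in $B_r(y)$, where $|u|\le Cr^{1-\eta}$ by \eqref{slope}. Altogether, pointwise,
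\begin{equation}\label{point}
|\nabla u_i|+\dd_i|\Delta u_i|\le C\dd_i^{-\eta},\qquad|c_{ij}|\le C\max\{\dd_i,\dd_j\}^{-2}.
\end{equation}

\step{Step 3: tangential derivatives.} Let $r=\dd(y)$, $\nu=\nu_{\bar y,2r}$ and $w_j=\pi_\nu\nabla u_j$. Since $\rho_j(\bar y)\le2\dd_j(y)$, Proposition \ref{fine} shows that $\Psi=\sum_j|w_j|/\dd_j(y)$ has $L^2$ average at most $Cr^{-\eta}$ in $B_r(y)$. By \eqref{sup} and \eqref{point}, for every ball $B_s\subset B_{r/2}(y)$,
\[
\sup_{B_{s/2}}\Psi\le C\Big(\fint_{B_s}\Psi^2\Big)^{1/2}+C\frac{s^2}{r^2}\sup_{B_s}\Psi+C\lambda .
\]
For $s/r$ small the middle term is absorbed by the usual covering argument, and $\Psi(y)\le Cr^{-\eta}$.

Now fix $i$ and $y$, and take instead $r=\dd_i(y)$, $\nu=\nu_{\bar y,2r}$ and $w_j=\pi_\nu\nabla u_j$. By \eqref{chain} and Proposition \ref{fine}, the directions just used at the points of $B_{r/2}(y)$ are within $Cr^{1-\eta}$ of $\pm\nu$. So $|w_j|\le C\dd^{-\eta}(r+\dd_j)$ in this ball, and by \eqref{point}
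\begin{equation}\label{tang}
r^{-1}|w_i|+r\sum_j|c_{ij}||w_j|\le C\dd^{-\eta}\qquad\text{in }B_{r/2}(y).
\end{equation}
In particular $|\Delta u_i||w_i|\le C\dd^{-\eta}$. Since $\dd_i$ is $1$-Lipschitz, a bounded set can be covered by balls $B_{r/8}(y)$, $r=\dd_i(y)$, such that the $B_{r/2}(y)$ have bounded overlap. It is enough to obtain estimates on these balls which can be summed by \eqref{vol}.

\step{Step 4: the case $p\ge1$.} We claim that, for all $q<\infty$,
\begin{equation}\label{ball}
\int_{B_{r/8}(y)}(G_i^q+T_i^q)\le C\int_{B_{r/2}(y)}\dd^{-\eta}.
\end{equation}
If $r^2c_i\le Cr^{-\eta}$ in $B_{r/4}(y)$, this follows from the interior $W^{1,q}$ estimate for \eqref{lin}, together with \eqref{GT}, \eqref{point} and \eqref{tang}. By Step 2, that bound on $c_i$ holds if $r>\dd(y)$, if $r\le K\rho(\bar y)$, or if $i$ belongs to the dominant group.

In the remaining case $\beta V_i$ is comparable to $\Lambda=\beta M(\bar y,r)^{p+1}$ in $B_{r/2}(y)$. We show that either the bound on $c_i$ holds again, or $r^{-2}|u_i|+|\Delta u_i|\le C$ in $B_{r/4}(y)$. In the second event \eqref{ball} follows from the $W^{2,q}$ estimate for $u_i$.

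For $p>1$, Lemma \ref{decay} gives $|u_i|\le C(\Lambda r^2)^{-1/(p-1)}+Cr^2$ in $B_{r/3}(y)$. If the first term is the larger one, then $r^2c_i\le C$. If not, then $|u_i|\le Cr^2$, and the same lemma gives $\Lambda|u_i|^p\le C$. For $p=1$ we may assume $\Lambda r^2>r^{-\eta}$. Iterating Lemma \ref{decay} $k$ times gives $|u_i|\le C_k((\Lambda r^2)^{-k}+\Lambda^{-1})$ in $B_{r/4}(y)$. So $\Lambda|u_i|\le C$ once $\eta(k-1)\ge2$, and the second alternative holds.

\step{Step 5: the case $p<1$.} Here $r=\dd(y)$. Take $\nu=e_N$, $v=r^{\eta-1}u_i(y+r\,\cdot)$ and $w=\nabla'v$. In $B_{1/2}$ we have $\Delta v=A\phi(v)-\tilde f$ with $0\le A\in C^1$. By \eqref{rough} and \eqref{tang},
\[
|v|+|\nabla v|+|A\phi(v)|+|\phi(v)\nabla A|\le C,\qquad|w|+|\phi(v)\nabla'A|+|\tilde f|\le Cr .
\]
So $v$ is bounded in $W^{2,s}(B_{1/4})$ for every $s<\infty$, while $\|\nabla w\|_{L^2(B_{1/4})}\le Cr$ by \eqref{cacc}. Interpolation gives $\int_{B_{1/4}}|\nabla w|^q\le Cr^{2-\eta}$ for $q\ge2$. Hence $\fint_{B_{r/8}(y)}G_i^q\le Cr^{2-q-\eta}$, and this can be summed for $q<3$.

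For $T_i$ it suffices to prove that, for all $q<\infty$,
\begin{equation}\label{prod}
\big\||\nabla v||\nabla w|\big\|_{L^q(B_{1/8})}\le Cr^{1-\eta}.
\end{equation}
On $\{|\nabla v|\le K'r\}$ this follows from the $W^{2,q}$ bound. Let $\gamma=|\nabla v(x)|>K'r$, with $x\in B_{1/8}$ and $K'$ large. Since $\nabla v$ is bounded in $C^{0,1/(1+\eta)}$, we have $\gamma/2\le|\pa_Nv|\le|\nabla v|\le2\gamma$ in $B_t(x)$, where $t=c\gamma^{1+\eta}$. In this ball $\phi(v)\in W^{1,1}$, and
\[
A\phi'(v)\,\pa_Nv=\pa_N(A\phi(v))-\phi(v)\pa_NA .
\]
So the nonnegative function $A\phi'(v)$ has integral at most $C/\gamma$ on every vertical chord. Therefore $A\phi'(v)w=\pa_N\omega$ with $|\omega|\le Cr/\gamma$, and
\[
\Delta w=\pa_N\omega+\phi(v)\nabla'A-\nabla'\tilde f\quad\text{in }B_t(x).
\]
The $W^{1,q}$ estimate gives
\[
\gamma\Big(\fint_{B_{t/2}(x)}|\nabla w|^q\Big)^{1/q}\le C\gamma\Big(\frac rt+\frac r\gamma\Big)\le Cr^{1-\eta},
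\]
and \eqref{prod} follows by Vitali's lemma.

\step{Step 6: the gradient bound.} For every $p$, we have bounded $\nabla P$ in all $L^q_{\loc}$. As $P$ is bounded in $L^1_{\loc}$, it is locally bounded. If $x\in\Gamma$ and $r\ge K\rho(x)$, Lemmas \ref{pers} and \ref{comp} give a point of $B_r(x)$ where $P\ge\frac12M(x,r)^2/r^2$. So $M(x,r)\le Cr$ for all $r\ge\rho(x)$, and \eqref{rough} yields $|\nabla u|^2+\beta W(u)\le C$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}
It remains to cross the singular set. Let $Q=(-1,1)^N$, and let $\cF(u)$ be one of
\[
\fint_QG^q\quad(1\le q<q_*),\qquad\fint_Q|\nabla P|^q\quad(1\le q<\infty),\qquad\sup_Q\big(|\nabla u|^2+\beta W(u)\big).
\]
Let $\Phi(\bar\beta,\lambda)$ be the supremum of $\cF(u)$ over all $u\in\cS(4Q;\beta,\lambda)$ with $|u|\le1$ and $\beta\le\bar\beta$. It is finite for $\bar\beta<\infty$. We claim that $\Phi(\infty,\lambda)<\infty$ for some $\lambda>0$.

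Let $u$ belong to this class, let $x+4rQ\subset4Q$, and suppose that $|u|\le\mu$ in $x+4rQ$, with $r^2\le\mu\le1$. By \eqref{scal}, $u(x+r\,\cdot)/\mu$ belongs to the same class. The three quantities for $u$ on $x+rQ$ equal those for the rescaled function on $Q$, multiplied respectively by
\begin{equation}\label{fact}
(\mu/r^2)^q,\qquad(\mu^2/r^3)^q,\qquad(\mu/r)^2 .
\end{equation}

If the claim fails, choose $\bar\beta_n<\infty$ with $\Phi_n:=\Phi(\bar\beta_n,1/n)\to\infty$, and $u_n$ in the corresponding class with $\cF(u_n)\ge\Phi_n/2$. We may assume that $\sup_{3Q}|u_n|>1/4$. Otherwise we bisect $Q$ and take $r=1/2$, $\mu=1/4$. The factors \eqref{fact} are at most $1$, so one of the $2^N$ rescaled functions has $\cF$ at least as large, and we replace $u_n$ by it. Each replacement divides the coupling by at least $4$, and $\cF\le C$ when the coupling is at most $1$. So for large $n$ the process stops.

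Since $\cF(u_n)\to\infty$, the couplings diverge, and $u_n\to u\in\cL(4Q)$. Let $\Sigma$ be as in Corollary \ref{sing}. Cover $\Sigma\cap\overline Q$ by finitely many small cubes $x_k+r_kQ$ centred on it. For large $n$ we can use \eqref{fact} on each of them, with $\mu=Cr_k^{3/2}$. These cubes then contribute to $\cF(u_n)$ at most
\[
C\Phi_n\sum_kr_k^{N-q/2},\qquad C\Phi_n\sum_kr_k^N,\qquad C\Phi_n\max_kr_k,
\]
respectively, with $C$ independent of the covering. In the first case $N-q/2>N-2$. In all cases we can therefore fix the covering so that the contribution is at most $\Phi_n/4$.

Every $x\in\overline Q\setminus\Sigma$ has a neighbourhood whose contribution is bounded in $n$. If not, take $s_k\to0$ such that $u_{x,s_k}$ converges to a model, and apply the same rescalings to $u_{n_k}$, with $n_k$ growing fast enough. We obtain an admissible sequence which contradicts Proposition \ref{local}. By compactness, $\Phi_n/2\le\Phi_n/4+C$. This is a contradiction, and the claim is proved.

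Under the assumptions of the theorem, $u_\beta$ belongs locally to $\cS(\,\cdot\,;\beta,C)$. Rescale with a fixed $\mu\ge\sup_\beta\|u_\beta\|_\infty$ and a fixed small $r$, and cover $\Omega'$ by finitely many cubes. The claim gives (2), (3) and the two $L^\infty$ bounds in (1). Finally $|D^2u_i|\le|\Delta u_i|+G$, so \eqref{L1} gives the $W^{2,1}$ bound. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
By (1), $\nabla u\in BV_{\loc}$ and $\nabla u_\beta\to\nabla u$ in $L^2_{\loc}$. If $a_{ij}>0$, the bound on $\beta W$ gives $\min\{|u_{i,\beta}|,|u_{j,\beta}|\}\le C\beta^{-1/(2p+2)}$. Hence $W(u_\beta)\le C\beta^{-1/(2p+2)}|\nabla W(u_\beta)|$, and $\beta W(u_\beta)\to0$ in $L^1_{\loc}$ by \eqref{L1}. So $P_\beta\to|\nabla u|^2$ in $L^1_{\loc}$, and (2) gives the rest.
\end{proof}

\appendix
\section{Linear Liouville theorems}

The first statement is the classical Phragm\'en--Lindel\"of principle.

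\begin{lemma}\label{PL}
Let $z\ge0$ be subharmonic in a half-space, with $z\le C(1+|x|)^\alpha$ for some $\alpha<1$. Then $z$ is bounded by the supremum of its boundary values. In particular, if $z$ has these properties in $\R^N$ and tends to $0$ uniformly as $x_N\to-\infty$, then $z\equiv0$.
\end{lemma}

Part (b) of the next lemma extends the nondegeneracy of the one-dimensional profile, proved in \cite{BLWZ} for $p=1$ and two components. The use of the quotients $w_i/U_i'$ goes back to Berestycki, Caffarelli and Nirenberg \cite{BCN}.

\begin{lemma}\label{liou}
Let $w\in H^1_{\loc}(\R^N)$ satisfy $\fint_{B_R}|w|^2\le CR^{2\alpha}$ for $R\ge1$, with $\alpha<1$.
\begin{itemize}
\item[(a)] If $w$ is scalar and $\Delta w=c(x_N)w$, with $c\ge0$ continuous and $c\not\equiv0$, then $w=0$.
\item[(b)] Let $U$ be as in Theorem \ref{entire}(b), with the trivial components removed, and let $c_i,c_{ij}$ be its coefficients. Suppose that $w_i=0$ outside $\{U_i>0\}$, that $c_iw_i^2\in L^1_{\loc}(\R^N)$, and that
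\[
\Delta w_i=c_iw_i+\sum_jc_{ij}w_j\quad\text{in }\{U_i>0\}.
\]
Then $w$ is a constant multiple of $U'$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: a Caccioppoli inequality.} In case (b), $U'$ solves the linear system and $c_{ij}U_i'U_j'\le0$. If each $\psi_i=s_iU_i'$ has compact support in $\{U_i>0\}$, integration by parts gives
\[
\int\Big[|\nabla\psi|^2+\sum_ic_i\psi_i^2+\sum_{i,j}c_{ij}\psi_i\psi_j\Big]=\int\mathcal Q(s),
\]
where
\[
\mathcal Q(s)=\sum_i(U_i')^2|\nabla s_i|^2+\frac12\sum_{i,j}c_{ij}|U_i'U_j'|(s_i-s_j)^2 .
\]
Let $\zeta$ be a cut-off function. By Hardy's inequality and dominated convergence, $\zeta w$ and $\zeta^2w$ are limits of such $\psi$ in $H^1$ and in the spaces $L^2(c_i\,dx)$. So we may test the system with $\zeta^2w$, and the left-hand side above, for $\psi=\zeta w$, equals $\int|w|^2|\nabla\zeta|^2$. By Fatou's lemma, $\sigma_i=w_i/U_i'$ satisfies
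\begin{equation}\label{bcn}
\int_{B_R}|\nabla'w|^2\le\int_{B_R}\mathcal Q(\sigma)\le\frac C{R^2}\int_{B_{2R}}|w|^2 .
\end{equation}
In case (a) the bound on $\nabla'w$ is the usual Caccioppoli inequality.

\step{Step 2: solutions of one variable.} In case (a), $|w|$ is then convex and sublinear, hence constant, and so $w=0$. In case (b), apply Lemma \ref{decay} to the component $U_i$ at the end where it is bounded. This gives $|t|^{p+1}U_i(t)^p\le Ct^{-2}$ there, and so $c_{ij}(t)\le C(1+|t|)^{-3}$. Thus $|w_i|''\ge-F$, where $F=\sum_jc_{ij}|w_j|$ satisfies $\int(1+|t|)F<\infty$. On each half-line $|w_i|$ differs from a convex function by a bounded one. Being sublinear, it is bounded. Now \eqref{bcn} in one variable gives $\mathcal Q(\sigma)=0$. So each $\sigma_i$ is constant, and the constants agree by Remark \ref{profile}.

\step{Step 3: reduction to one variable.} Both problems are linear and invariant under translations in $x'$. By Step 1, every $k$-th order finite difference $\hat w$ of $w$ in $x'$ is a solution with $\fint_{B_R}|\hat w|^2\le CR^{2\alpha-2k}$. These differences vanish when $2k>N+2\alpha$. If $w\ne0$, let $k\ge0$ be the largest order of a nonzero difference $\hat w$. Then $\hat w$ depends only on $x_N$. In case (a) this contradicts Step 2. In case (b), $\hat w$ is a nonzero multiple of $U'$, whose $L^2$ averages are bounded below. So $k\le\alpha$, that is, $k=0$.
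\end{proof}

\end{document}
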